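# Full-range well-posedness, small-data blow-up and sharp lifespan for the incompressible Navier–Stokes–Korteweg system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the local well-posedness theorem of Burtea and Charve to all dimensions $n\ge2$ and all $1\le p<2n$, with no smallness assumption. We then prove that, for $p>n/(n-1)$, these solutions can blow up in finite time. This happens in every dimension, for a fluid initially at rest whose density is arbitrarily close to a constant in $C^{1,\alpha}$. The blow-up time has the same order as the Burtea–Charve lower bound on the lifespan, which is therefore sharp. The proof also gives small-data blow-up for two-dimensional viscous non-resistive MHD.

## 1. Introduction

On $\mathbb R^n$, $n\ge2$, consider
$$
\begin{cases}
\partial_t\rho+u\cdot\nabla\rho=0,\qquad \operatorname{div}u=0,\\
\rho(\partial_tu+u\cdot\nabla u)-\bar\mu\operatorname{div}(\mu(\rho)D(u))+\nabla P=-\bar\kappa\operatorname{div}(k(\rho)\nabla\rho\otimes\nabla\rho).
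\end{cases}\tag{1.1}
$$
Here $(\nabla u)_{il}=\partial_iu_l$, $D(u)=\nabla u+(\nabla u)^T$, and $\bar\mu,\bar\kappa>0$. The functions $\mu,k$ are smooth on $(0,\infty)$, with $\mu>0$ and $\mu(1)=k(1)=1$.

Put $\mathcal B_p=\dot B^{n/p}_{p,1}$ and $\mathcal X_p=\dot B^{n/p-1}_{p,1}$. The data satisfy
$$
u_0\in\mathcal X_p,\quad \operatorname{div}u_0=0,\quad \rho_0-1,\ \nabla\rho_0\in\mathcal B_p,\quad \inf\rho_0>0. \tag{1.2}
$$
Let $\mathcal E_T$ be the space of pairs $(u,\nabla P)$ with $u\in C([0,T];\mathcal X_p)$ and $\partial_tu,\nabla^2u,\nabla P\in L^1(0,T;\mathcal X_p)$. A *$p$-solution* is a solution with $(u,\nabla P)\in\mathcal E_T$ and $\rho-1,\nabla\rho\in C([0,T];\mathcal B_p)$. Its maximal existence time is denoted $T_p^*$.

### Previous results

Burtea and Charve [BC], building on [DM] and [B], proved the following.

- There is a unique local $p$-solution if $n=2$, $1<p<4$, or if $n=3$, $6/5<p<4$.
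- The same holds for $n\ge2$ and $1\le p<2n$ if $\|\rho_0-1\|_{\mathcal B_p}$ is small. If $\|u_0\|_{\mathcal X_p}/\bar\mu$ is also small, then $T_p^*\ge c(\rho_0)\bar\mu/\bar\kappa$.

Later work includes local strong solutions and blow-up criteria in bounded domains [TW, Li]. For $\bar\kappa=0$, constant viscosity, $n=3$ and $p=2$, Xu [X] proved global maximal regularity with large density variations. To my knowledge, no singular solution of (1.1) was known. A preprint claiming small-data global existence is discussed in the remark below.

### New results

**Theorem 1.** *Let $n\ge2$ and $1\le p<2n$. For all data (1.2), system (1.1) has a unique local $p$-solution.*

Let $H$ be the inverse, defined near $0$, of the function $\rho\mapsto\int_1^\rho\sqrt{k/\mu}$. Thus $H(0)=H'(0)=1$.

**Theorem 2.** *Let $n\ge2$, $n<q<2n$ and $\frac n{n-1}<p\le q$. There are $\alpha\in(0,1)$, constants $C,\delta_0>0$, and a compactly supported function*
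$$\Theta\in B^{1+n/p+\alpha}_{p,1}\subset C^{1,\alpha},$$
*smooth away from the origin, with the following property. Suppose that $0<\delta\le\delta_0$ and $\bar\kappa\delta^2\le\delta_0\bar\mu^2$. Then the $q$-solution with data $\rho_0=H(\delta\Theta)$, $u_0=0$ satisfies*
$$
\frac{\bar\mu}{2\bar\kappa\delta^2}\le T_q^*\le\frac{C\bar\mu}{\bar\kappa\delta^2},
\qquad
\frac1C\le\frac{\bar\kappa}{\bar\mu}\,(T_q^*-t)\,\|\nabla\rho(t)\|_\infty^2\le C\quad(0\le t<T_q^*).
$$

These data satisfy (1.2), and $T_p^*\le T_q^*$ by embedding and uniqueness. So for every $p\in(\frac n{n-1},2n)$ there are two consequences.

- Fixing $\bar\mu,\bar\kappa$ and letting $\delta\to0$ shows that **small-data global existence fails**.
- Fixing a small $\delta$ and letting $\bar\kappa\to0$ shows that **the lifespan bound $c\bar\mu/\bar\kappa$ of [BC] is sharp**.

I do not claim blow-up for $C^\infty$ data or for $p\le n/(n-1)$.

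**Corollary 3.** *Let $2<q<4$ and $\nu>0$. Consider on $\mathbb R^2$ the system*
$$
\partial_tu+u\cdot\nabla u-\nu\Delta u+\nabla P=B\cdot\nabla B,\quad 
\partial_tB+u\cdot\nabla B=B\cdot\nabla u,\quad \operatorname{div}u=\operatorname{div}B=0 .
$$
*For some $\alpha>0$ there are compactly supported fields $B_0$, arbitrarily small in $C^\alpha\cap\mathcal B_q$, such that the solution with data $(0,B_0)$ has a finite lifespan $T^*$ and $\|B(t)\|_\infty\asymp(T^*-t)^{-1/2}$.*

This MHD system has a unique local solution for data in $\mathcal X_q\times\mathcal B_q$ [LTY]. The negative results in [CNY, BGG] concern norm inflation outside that class.

**Remark.** The main theorem of the preprint [SW] asserts small-data global existence for $n=2,3$ and $1<p<n$, together with $t^{1/2}\nabla\rho\in L^\infty(\mathbb R_+\times\mathbb R^n)$. For $n=3$ this conflicts with Theorem 2. That statement cannot hold as written, independently of the present paper. If $\rho_0-1\not\equiv0$ has compact support, incompressible transport preserves both $\|\rho-1\|_\infty$ and the measure of the support. Hence $\|\nabla\rho(t)\|_\infty$ stays bounded below.

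### Method and credit

The singular density is a sum of oscillating layers at geometrically decreasing scales. Each layer creates a hyperbolic strain that steepens all smaller layers.

Blow-up through infinitely many separated pieces is an idea of Córdoba, Martínez-Zoroa and Zheng for the Euler equations [CMZ]; see also [CM]. The use of a small Hölder exponent to make self-interaction perturbative goes back to Elgindi [E].

Three further ingredients are needed here:

- a reduction to the stationary Stokes system that remains valid up to the singular time;
- a layer profile with a prescribed strain response;
- a cancellation in the oscillating stress, in the spirit of Chemin's striated regularity [Ch].

The Fredholm argument of Section 2 adapts that of Iwaniec and Sbordone [IS].

### Standard tools

We use the basic Littlewood–Paley and transport theory of [BCD], and in particular the following facts.

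**(T1)** $\mathcal B_p$ is an algebra of continuous functions vanishing at infinity. It is stable under smooth functions vanishing at $0$. If $p<2n$, it multiplies $\dot B^s_{p,1}$ for $n/p-1\le s\le n/p$.

**(T2)** For $s\le n/p$ and $\eta>0$, the system $\eta\partial_tW-\Delta W+\nabla\varpi=F$, $\operatorname{div}W=0$ is uniquely solvable, and
$$
\eta\|W\|_{L^\infty_T\dot B^s_{p,1}}+\|(\eta\partial_tW,\nabla^2W,\nabla\varpi)\|_{L^1_T\dot B^s_{p,1}}
\le C\big(\eta\|W(0)\|_{\dot B^s_{p,1}}+\|F\|_{L^1_T\dot B^s_{p,1}}\big).
$$
The constant is independent of $T$ and $\eta$. The same holds for the heat equation.

We write $\mathbb P$ for the Leray projector, $\mathcal Q=I-\mathbb P$, and $[\,\cdot\,]_\beta$ for the Hölder seminorm.

## 2. Proof of Theorem 1

In this section $\mathcal B=\mathcal B_p$ and $\mathcal X=\mathcal X_p$, with $1\le p<2n$.

**Lemma 4.** *If $a-1\in\mathcal B$ and $\inf a>0$, then $T_a=\mathcal Qa$ is an isomorphism of $\mathcal Q\mathcal X$.*

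*Proof.* Let $\mathcal W$ be either $\mathcal X$ or $\mathcal X\cap L^2$. We first show that $[\mathcal Q,b]$ is compact on $\mathcal W$ for $b\in\mathcal B$. By (T1) and density, we may assume $\hat b\in C_c^\infty(\mathbb R^n\setminus\{0\})$. Put $C_l=[\mathcal Q,b]\dot\Delta_l$.

Fix $l$ and let $F$ range over a bounded subset of $\mathcal W$. By Arzelà–Ascoli, $b\dot\Delta_lF$ and $b\mathcal Q\dot\Delta_lF$ range over relatively compact subsets of $L^1$. Their spectra lie in a fixed ball. On such functions the $L^1$ norm dominates the $\mathcal W$ norm, by Bernstein's inequality and $n\ge2$. So $C_l$ is compact.

Since $\|\dot\Delta_lF\|_\infty\le C2^l\|F\|_{\mathcal X}$, the same observation gives $\|C_l\|\le C2^l$ for $l\le0$. For large $l$, all functions involved have spectrum in an annulus of size $2^l$, and the usual first-order commutator estimate gives $\|C_l\|\le C2^{-l}$. Hence $[\mathcal Q,b]=\sum_lC_l$ is compact.

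It follows that $T_{1/a}$ inverts $T_a$ modulo compact operators. The homotopy $1+\tau(a-1)$ shows that $T_a$ has index zero on $\mathcal Q\mathcal W$.

On $\mathcal Q(\mathcal X\cap L^2)$ the operator $T_a$ is injective, because $\langle T_aF,F\rangle=\int a|F|^2$. It is therefore onto. Its range in $\mathcal Q\mathcal X$ is thus dense as well as closed. Having index zero, $T_a$ is bijective on $\mathcal Q\mathcal X$. ∎

**Lemma 5.** *Let $(\rho_0,u_0)$ satisfy (1.2) and put $\mu_0=\bar\mu\mu(\rho_0)$. There are $T_0,C>0$, depending on $\rho_0$ and $\mu_0$, such that for $T\le T_0$ the problem*
$$
\rho_0\partial_tu-\operatorname{div}(\mu_0D(u))+\nabla P=f,\quad \operatorname{div}u=\operatorname{div}\mathsf M,\quad u(0)=u_0, \tag{2.1}
$$
*with $\mathsf M(0)=0$, has a unique solution in $\mathcal E_T$, and*
$$
\|(u,\nabla P)\|_{\mathcal E_T}\le C\big(\|u_0\|_{\mathcal X}+\|(f,\partial_t\mathsf M,\nabla\operatorname{div}\mathsf M)\|_{L^1_T\mathcal X}\big).
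$$

*Proof.* Subtracting $\mathcal Q\mathsf M$ from $u$, we may assume $\mathsf M=0$. We first prove the estimate for a given solution.

The class $\mathcal A=\{g\in\mathbb R+\mathcal B:\nabla g\in\mathcal B\}$ is stable under products and smooth functions. It contains $a=1/\rho_0$ and $\nu=\mu_0/\rho_0$. The equation reads
$$
\partial_tu-\nu\Delta u=F:=af+aD(u)\nabla\mu_0-a\nabla P .
$$

*Pressure.* Put $\Lambda_{il}=\partial_lu_i-\partial_iu_l$. Then $\nu\Delta u_i=\sum_l\partial_l(\nu\Lambda_{il})-(\Lambda\nabla\nu)_i$, and the first term is divergence free by antisymmetry. Applying $\mathcal Q$ gives
$$T_a\nabla P=\mathcal Q\big(af+aD(u)\nabla\mu_0-\Lambda\nabla\nu\big).$$
By Lemma 4 and (T1),
$$
\|\nabla P\|_{\mathcal X}+\|F\|_{\mathcal X}\le C(\|f\|_{\mathcal X}+\|u\|_{\mathcal B}). \tag{2.2}
$$

*Velocity.* For $g\in\mathcal A$, Bony's decomposition gives
$$\|g\nabla u\|_{\mathcal B}\le C\|g\|_\infty\|\nabla u\|_{\mathcal B}+C\|\nabla g\|_{\mathcal B}\|\nabla u\|_{\dot B^{-1}_{\infty,\infty}}.$$
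Since $g\Delta u=\operatorname{div}(g\nabla u)-\nabla g\cdot\nabla u$, we obtain, with $C=C(n,p)$,
$$
\|g\Delta u\|_{\mathcal X}\le C\|g\|_\infty\|\nabla^2u\|_{\mathcal X}+C\|\nabla g\|_{\mathcal B}\|u\|_{\mathcal B}. \tag{2.3}
$$

Take a finite smooth partition of unity $(\chi_i)$ on $[\inf\nu,\sup\nu]$. Take also cutoffs $\tilde\chi_i$, equal to $1$ near $\operatorname{supp}\chi_i$ and supported in short intervals around points $\nu_i$ of that range. Then $u^i=\chi_i(\nu)u$ solves
$$
\partial_tu^i-\nu_i\Delta u^i=\chi_i(\nu)F+(\nu-\nu_i)\tilde\chi_i(\nu)\Delta u^i-\nu[\Delta,\chi_i(\nu)]u .
$$
The last term has $\mathcal X$ norm at most $C\|u\|_{\mathcal B}$, because $\nabla\chi_i(\nu)\in\mathcal B$ and $\Delta\chi_i(\nu)\in\mathcal X$. If the intervals are short enough, (2.3) lets us absorb the leading part of the second term in (T2). Summing over $i$ and using (2.2),
$$
\|(u,\nabla P)\|_{\mathcal E_T}\le C\big(\|u_0\|_{\mathcal X}+\|f\|_{L^1_T\mathcal X}+\|u\|_{L^1_T\mathcal B}\big).
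$$
By interpolation, $\|u\|_{L^1_T\mathcal B}\le C\sqrt T\|(u,\nabla P)\|_{\mathcal E_T}$. This proves the estimate for small $T$.

The estimate applies to every pair of coefficients on the segment from $(1,\bar\mu)$ to $(\rho_0,\mu_0)$. It is stable under perturbations that are small in $\mathcal B$, so it is uniform on this compact segment. Existence follows from (T2) by the method of continuity. ∎

*Proof of Theorem 1.* We use the Lagrangian formulation of [DM] and [BC, §§2.2, 4.2]. For $1\le p<2n$, and while $\|\nabla u\|_{L^1_T\mathcal B}$ is small, $p$-solutions correspond through the flow to solutions in $\mathcal E_T$ of (2.1) with
$$
\mathsf A=\operatorname{adj}\Big(I+\int_0^t(\nabla u)^T\Big),\qquad \mathsf M=(I-\mathsf A)u,
$$
$$
f=(I-\mathsf A^T)\nabla P+\operatorname{div}\Big[\mu_0\mathsf A\big(\mathsf A^T\nabla u+(\nabla u)^T\mathsf A\big)-\mu_0D(u)-\bar\kappa k(\rho_0)\mathsf A\big(\mathsf A^T\nabla\rho_0\otimes\mathsf A^T\nabla\rho_0\big)\Big].
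$$
This change of variables requires no smallness of $\rho_0-1$.

Put $|(u,\nabla P)|_T=\|(\partial_tu,\nabla^2u,\nabla P)\|_{L^1_T\mathcal X}+\|u\|_{L^2_T\mathcal B}$. Consider the pairs with $u(0)=u_0$ and $|(u,\nabla P)|_T\le r\le1$. Since $\mathsf A$ is a polynomial in $\int_0^t\nabla u$, (T1) gives
$$\|\mathsf A-I\|_{L^\infty_T\mathcal B}+\|\partial_t\mathsf A\|_{L^2_T\mathcal X}\le Cr,$$
together with the corresponding Lipschitz bounds. By Piola's identity, $\operatorname{div}\mathsf M=\operatorname{tr}((I-\mathsf A)(\nabla u)^T)$.

Hence $(f,\partial_t\mathsf M,\nabla\operatorname{div}\mathsf M)$ has norm at most $C(r^2+T)$ in $L^1_T\mathcal X$, and depends on $(u,\nabla P)$ with Lipschitz constant at most $C(r+T)$. For the solution of (2.1) with $f=\mathsf M=0$, the quantity $|\cdot|_T$ tends to $0$ with $T$. Choosing first $r$ and then $T$ small, Lemma 5 yields a contraction.

Every solution lies in this ball for small $T$. This gives local uniqueness, and hence uniqueness. ∎

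## 3. Reduction to the stationary Stokes system

From now on $p,q$ are as in Theorem 2, $\mathcal B=\mathcal B_q$, $\mathcal X=\mathcal X_q$ and $m=n-1$. Fix $\gamma,\beta>0$ such that
$$
\gamma\le\tfrac1{100},\qquad \tfrac\gamma2+(1+\gamma)\tfrac np<m,\qquad \tfrac nq+\beta<1,\qquad (2n+1)\beta\le\gamma. \tag{3.1}
$$
The second condition is where $p>n/(n-1)$ is used.

Let $\lambda=\bar\kappa\delta^2/\bar\mu$ and $\eta=\lambda/\bar\mu$. Write
$$
\rho(t)=H(\delta\theta(\lambda t)),\qquad u(t)=\lambda v(\lambda t),\qquad P(t)=\bar\mu\lambda\,\mu(\rho(t))\,\pi(\lambda t),
$$
where $P$ is normalized to lie in $L^1_t\mathcal B$. In the new time variable, set
$$
\sigma=\nabla\theta\otimes\nabla\theta,\quad \varrho=\rho/\mu(\rho),\quad g=\nabla\log\mu(\rho),\quad \mathbb T=D(v)-\pi I-\sigma .
$$
The definition of $H$ gives $k(\rho)\nabla\rho\otimes\nabla\rho=\delta^2\mu(\rho)\sigma$. After division by $\mu(\rho)$, system (1.1) becomes
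$$
\begin{cases}
\partial_t\theta+v\cdot\nabla\theta=0,\qquad\operatorname{div}v=0,\qquad v(0)=0,\\
\eta\varrho(\partial_tv+v\cdot\nabla v)-\Delta v+\nabla\pi=-\operatorname{div}\sigma+\mathbb Tg .
\end{cases}\tag{3.2}
$$

Let $\mathbb O$ be the Oseen tensor, and define
$$\mathcal S\sigma=-\mathbb O*\operatorname{div}\sigma=\Delta^{-1}\mathbb P\operatorname{div}\sigma.$$
The kernel of $\mathcal S$ is smooth away from $0$ and homogeneous of degree $1-n$. The operator $\nabla\mathcal S$ is a Calderón–Zygmund multiplier, and $\mathcal S(fI)=0$ for scalar $f$. Put
$$U=\mathcal S\sigma,\qquad \pi_U=-\Delta^{-1}\operatorname{div}\operatorname{div}\sigma,\qquad w=v-U.$$

The next lemma controls $w$ without any $L^\infty$ bound on $\nabla\theta$.

**Lemma 6.** *Given $K_0,h>0$, the following holds for all sufficiently small $\delta,\eta$. Suppose a $q$-solution of (3.2) on $[0,T]$, $T\le K_0$, satisfies $\operatorname{supp}\theta(t)\subset\{|x|\le K_0\}$ and $\|\nabla\theta(t)\|_{4q}\le K_0$. Then*
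$$
\int_0^T\Big(\|\nabla w\|_{\mathcal B\cap\dot B^{n/q+\beta}_{q,1}}+\|\nabla w\|_\infty+[\nabla w]_\beta\Big)dt\le h .
$$
*Moreover, $\partial_tv$ and $\nabla(\pi-\pi_U)$ are bounded in $L^1_T\mathcal X$ independently of $T$.*

*Proof.* Let $\mathcal Y=\mathcal X\cap\dot B^{n/q-1+\beta}_{q,1}$. By (T1), $\mathcal B$ multiplies $\mathcal Y$. By (3.1) and Bernstein's inequality, $L^{3/2}\cap L^q\subset\mathcal Y$. Also
$$\|\varrho-1\|_{\mathcal B}\le C\|\varrho-1\|_{W^{1,q}}\le C\delta,\qquad \|g\|_{2q}\le C\delta.$$

For a large integer $J$, split $U=U^\flat+U^\sharp$ with $U^\flat=\dot S_{-J}U$. Put $W=v-U^\sharp$ and $\varpi=\pi-\pi_U$. Then $W(0)=-U^\sharp(0)$ and
$$
\eta\partial_tW-\Delta W+\nabla\varpi=-\Delta U^\flat+\eta(1-\varrho)\partial_tW-\eta\varrho(\partial_tU^\sharp+v\cdot\nabla v)+\mathbb Tg. \tag{3.3}
$$

The stress $\sigma$ is bounded in $L^1\cap L^{2q}$. Bernstein's inequality and Mikhlin's theorem give
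$$
\|\Delta U^\flat\|_{\mathcal Y}\le C2^{-nJ},\qquad \|U^\sharp\|_{W^{1,r}}+\|\pi_U\|_r\le C_J\quad(\tfrac32\le r\le2q).
$$
In particular $U^\sharp$ is bounded in $L^\infty\cap\mathcal Y$. Next,
$$\partial_t\sigma=-\sum_i\partial_i(v_i\sigma)-(\nabla v)\sigma-\sigma(\nabla v)^T,$$
and both $(1-\dot S_{-J})\mathcal S$ and $(1-\dot S_{-J})\mathcal S\partial_i$ are bounded on $L^r$. Since $\sigma$ and $g$ are supported in a fixed ball, Hölder's inequality gives
$$
\|\partial_tU^\sharp\|_{\mathcal Y}\le C_J\big\|(|v|+|\nabla v|)|\sigma|\big\|_q\le C_J(1+\|W\|_\infty+\|\nabla W\|_\infty),
$$
$$
\|\mathbb Tg\|_{\mathcal Y}\le C\|\mathbb Tg\|_q\le C_J\delta(1+\|\nabla W\|_\infty+\|\varpi\|_\infty).
$$

The pair $(W,\nabla\varpi)$ belongs to the maximal regularity class over $\mathcal X$. It also belongs to the one over $\mathcal Y$. To see this, regard (3.3) as a linear equation with the two perturbations $\eta(1-\varrho)\partial_tW$ and $-\eta\varrho W\cdot\nabla v$. The remaining terms lie in $L^1_T\mathcal Y$. Since $\delta$ is small and $\nabla v\in L^1_T\mathcal B$, (T2) and a contraction on finitely many subintervals solve this equation uniquely in both classes.

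Consequently
$$\mathcal N(t)=\eta\|W\|_{L^\infty_t\mathcal Y}+\|(\eta\partial_tW,\nabla^2W,\nabla\varpi)\|_{L^1_t\mathcal Y}$$
is finite and continuous, and $\mathcal N(0)\le C_J\eta$. Writing $v\cdot\nabla v=v\cdot\nabla W+v\cdot\nabla U^\sharp$, we get
$$
\|v\cdot\nabla v\|_{\mathcal Y}\le C\|W\|_{\mathcal Y}\|\nabla W\|_{\mathcal B}+C_J(1+\|W\|_\infty+\|\nabla W\|_{\mathcal B}).
$$
Interpolation gives $\|W\|_{L^2_tL^\infty}\le C\eta^{-1/2}\mathcal N$. Thus (T2) yields
$$
\mathcal N\le C(2^{-nJ}+\mathcal N^2)+C_J(\delta+\sqrt\eta)(1+\mathcal N).
$$
Choose $J$ large and then $\delta,\eta$ small. By continuity, $\mathcal N(T)$ is as small as we wish. Since $w=W-U^\flat$, the lemma follows. ∎

## 4. The initial density

Write $x=(y,z)\in\mathbb R^{n-1}\times\mathbb R$, and let $E=\operatorname{diag}(1,\dots,1,-m)$. We call a function or field *symmetric* if it is invariant, respectively equivariant, under $O(n-1)\times O(1)$. The $i$-th component of a symmetric vector field is odd in $x_i$. If the field is divergence free, its gradient at $0$ is a multiple of $E$.

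For symmetric $f$ with compact support away from $0$,
$$
\nabla\mathcal S(f\,\mathbf e_n\otimes\mathbf e_n)(0)=\Big(\int\Gamma f\Big)E,\qquad \Gamma=\tfrac1m\partial_z^2\mathbb O_{nn}. \tag{4.1}
$$
The kernel $\Gamma$ is symmetric and homogeneous of degree $-n$. It is not identically zero: on the $z$-axis, $\mathbb O_{nn}$ is a nonzero multiple of $|z|^{2-n}$, or of $\log|z|$ plus a constant when $n=2$.

### A profile with prescribed response

Set
$$M=\gamma^{-2},\qquad \varepsilon=\gamma e^{-M}/3 .$$
Fix a continuous $G_0:\mathbb R\to[0,1]$ with $G_0=0$ on $(-\infty,1]$ and $G_0=1$ on $[2,\infty)$. Define
$$G[f](\phi)=e^{2m\phi}\int\Gamma(e^{\phi E}X)f(X)\,dX .$$

**Lemma 7.** *There is a symmetric $A\in C_c^\infty(\{z\ne0\})$ such that*
$$\big|G[A^2/2](\phi)-G_0(\phi)\big|\le\tfrac\varepsilon2e^\phi\qquad\text{for all }\phi\le M.$$

*Proof.* The function $\Gamma(e^{\phi E}\cdot)$ is a derivative of a function homogeneous of degree $1-n$. It therefore has mean zero on the unit sphere. Since $\det e^{\phi E}=1$, we also have
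$$
\int_{S^{n-1}}|\Gamma(e^{\phi E}X)|\le C\int_{S^{n-1}}|e^{\phi E}X|^{-n}=C|S^{n-1}|. \tag{4.2}
$$
Hence the functions $e^{-\phi}G[f]$, for symmetric $0\le f\in C_c^\infty(\{z\neq0\})$, form a convex cone in $C_0((-\infty,M])$. We claim that this cone is dense.

If not, Hahn–Banach gives a nonzero finite signed measure on $(-\infty,M]$ that is nonnegative on the cone. Multiplying it by $e^{(2m-1)\phi}$, we obtain a nonzero finite measure $\nu$ with
$$\Psi(X):=\int\Gamma(e^{\phi E}X)\,d\nu(\phi)\ge0\qquad(X_n\ne0).$$
The function $\Psi$ is homogeneous and continuous on $\{X_n\ne0\}$. By (4.2) and Fubini it has mean zero on the sphere, so $\Psi=0$.

Evaluating at $X=(\mathbf e_1,e^\tau)$ gives
$$\int F(\tau-n\phi)\,d\nu(\phi)=0\quad(\tau\in\mathbb R),\qquad F(\tau)=e^\tau\Gamma(\mathbf e_1,e^\tau).$$
Here $F\not\equiv0$ and $|F(\tau)|\le Ce^{-|\tau|}$. So $\hat F$ is real analytic with isolated zeros. This forces $\hat\nu=0$, a contradiction.

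Now approximate $e^{-\phi}G_0$ by $e^{-\phi}G[f]$. Take $A=\chi\sqrt{2(f+\tau)}$, where $\tau>0$ is small and $\chi\in C_c^\infty(\{z\ne0\})$ is a symmetric cutoff equal to $1$ on $\operatorname{supp}f$. ∎

### The layers

Choose $K\ge1$ with $\operatorname{supp}A\subset\mathcal C_K:=\{|y|\le K,\ K^{-1}\le|z|\le K\}$. Put $K_1=4Ke^{nM}$ and $R=16K_1^2$.

From now on, constants $C$ may depend on everything fixed so far. They are independent of $j$, $T$, $\delta$, $\eta$ and of a small parameter $h>0$. We choose $h$ next, and $\delta,\eta$ last.

For $j\ge0$ let
$$
\ell_j=jh-28,\qquad a_j=he^{\gamma\ell_j},\qquad N_j=h^{-1}e^{(n+\gamma)\ell_j}.
$$
The deformation of layer $j$ will be described by a function $\phi_j(t)$ with $\phi_j(0)=-\ell_j$. In terms of it, define
$$
X_j(t,x)=R^je^{-\phi_jE}x,\qquad Z_j(t)=R^{-j}e^{-m\phi_j},\qquad \Omega_j^K(t)=\{x:X_j(t,x)\in\mathcal C_K\}.
$$
Then $|\Omega_j^{2K}|=CR^{-jn}$, and
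$$
\Omega_j^{2K}\subset\{Z_j/K_1\le|x|\le K_1Z_j\}\qquad\text{whenever }\phi_j\le M. \tag{4.3}
$$
The initial datum is
$$
\Theta=\sum_{j\ge0}\Theta_j,\qquad \Theta_j(x)=\frac{\sqrt{a_j}}{R^jN_j}\,A(X_j(0,x))\cos\frac{N_jz}{Z_j(0)} .
$$
For small $h$ we have $Z_{j+1}(0)\le2Z_j(0)/R$. So the supports are disjoint and accumulate only at $0$.

Put $\lambda_j=N_j/Z_j(0)=h^{-1}R^je^{(1+\gamma)\ell_j}$. Since $|\nabla X_j(0)|\le C\lambda_j$,
$$\|\nabla^l\Theta_j\|_r\le C_l\sqrt{a_j}\,e^{-m\ell_j}\lambda_j^{l-1}R^{-jn/r}\qquad(l\ge0,\ 1\le r\le\infty).$$
By interpolation,
$$\|\Theta_j\|_{B^{1+n/p+\alpha}_{p,1}}\le C_h\,e^{-c\ell_j}\lambda_j^\alpha,\qquad c=m-\tfrac\gamma2-(1+\gamma)\tfrac np>0.$$
This is summable for small $\alpha=\alpha(h)>0$. Hence $\Theta$ has the regularity stated in Theorem 2.

## 5. The dynamics of the layers

Let $(\theta,v,\pi)$ be the maximal $q$-solution of (3.2) with $\theta(0)=\Theta$, defined on $[0,T^*)$. By uniqueness it is symmetric. Let $\Phi_t$ be the flow of $v$, and put
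$$\theta_j=\Theta_j\circ\Phi_t^{-1},\qquad\sigma_j=\nabla\theta_j\otimes\nabla\theta_j,\qquad U_j=\mathcal S\sigma_j.$$
The supports remain disjoint, so $v=w+\sum_jU_j$.

Define the scalars $s_j(t)$ and $s_*(t)$ by $\nabla U_j(t,0)=s_jE$ and $\nabla w(t,0)=s_*E$. Then set
$$
S_j=s_*+\sum_{i<j}s_i,\qquad \phi_j=-\ell_j+\int_0^tS_j,\qquad L=\int_0^t\sum_{i\ge0}s_i,\qquad d_j=L-\ell_j .
$$
Thus $S_j$ is the strain felt by layer $j$, and $L$ is the total stretching produced by all layers.

On compact subintervals of $[0,T^*)$ the flow is uniformly bi-Lipschitz and fixes $0$. There, $|s_j|$ is at most a constant times $\|\nabla\Theta_j\|_\infty^2$. So $\sum|s_j|$ converges uniformly, and $L$ is $C^1$.

Consider the following conditions, for all $j\ge0$:

- **(B1)** $L'\ge16e^{\gamma L}$.
- **(B2)** $\phi_j\le\min(M,d_j+1)$.
- **(B3)** $\int_0^t\max(-S_j,0)\le1$.
- **(B4)** $\Phi_t(\Omega_j^K(0))\subset\Omega_j^{2K}(t)$ and $\|\nabla\theta_j\|_\infty\le2\|A\|_\infty\sqrt{a_j}\,e^{m\phi_j}$.

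**Proposition 8.** *If $h$ is small, and then $\delta,\eta$ are small, conditions (B1)–(B4) hold on $[0,T^*)$. On that interval,*
$$
17e^{\gamma L}\le L'\le\tfrac2\gamma e^{\gamma L},\qquad C^{-1}he^{\gamma L}\le\|\nabla\theta\|_\infty^2\le Ce^{\gamma L},\qquad \|\nabla U\|_\infty\le Ce^{\gamma L}. \tag{5.1}
$$

*Proof.* Assume (B1)–(B4) on $[0,T]$, with $T<T^*$. In Steps 1–5 we improve each condition by a margin independent of $j$.

### Step 1. First consequences

By (B1), $T\le1/(16\gamma)$. Changing variables from time to $d_j$, we also get, for $F\ge0$,
$$
\int_0^ta_jF(d_j)\,d\tau\le\frac h{16}\int_{-\infty}^{d_j(t)}F(s)e^{-\gamma s}\,ds. \tag{5.2}
$$
Put
$$r_j=a_je^{\phi_j},\qquad \Pi_j=e^{n\beta(M-\phi_j)}\ge1.$$
We have $\Pi_jr_j\le Ca_je^{\phi_j/2}$. By (B2), $r_j\le he^Me^{\gamma L}e^{-\gamma|d_j|}$, and the numbers $d_j$ have spacing $h$. Using (5.2), (B2) and the definition of $\varepsilon$, we obtain
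$$
\int_0^T\Pi_jr_j\,dt\le Ch,\qquad \varepsilon\sum_jr_j\le e^{\gamma L}. \tag{5.3}
$$
By (B2), (B4) and (4.3),
$$|s_j|\le C\|\sigma_j\|_\infty\le Cr_j. \tag{5.4}$$
Hence $|\phi_{j+1}-\phi_j|=|\int_0^ts_j-h|\le Ch$. Also $\phi_0\ge27$ by (B3). For small $h$, it follows that
$$
Z_0\le1,\qquad Z_{j+1}\le\tfrac2RZ_j,\qquad r_i\le2^{|i-j|}r_j,\qquad \Pi_jZ_j^\beta\le C. \tag{5.5}
$$
In particular $\theta$ is supported in $\{|x|\le K_1\}$, and
$$\|\nabla\theta\|_{4q}\le C\sum_j\sqrt{a_j}R^{-jn/(4q)}\le C.$$
So Lemma 6 applies. For $\delta,\eta$ small, independently of $T$,
$$
\int_0^T\big(|s_*|+[\nabla w]_\beta\big)dt\le h. \tag{5.6}
$$

### Step 2. The velocity near one layer

Fix $j$. We use the time-dependent norm
$$\|F\|_j=\|F\|_\infty+Z_j^\beta[F]_\beta .$$
Let $\omega$ be a smooth radial cutoff, equal to $1$ on $\{K_1^{-1}\le|x|\le K_1\}$ and supported in $\{(2K_1)^{-1}\le|x|\le2K_1\}$. Put
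$$v^j=\omega(x/Z_j)(v-S_jEx),\qquad V_j=\|\nabla v^j\|_j.$$
We have
$$
v-S_jEx=U_j+\sum_{i<j}(U_i-s_iEx)+\sum_{i>j}U_i+(w-s_*Ex).
$$
By (4.3), (5.4), (5.5) and the choice of $R$, the kernel of $\mathcal S$ gives the following bounds.

- If $i<j$, then $|\nabla^2U_i|\le Cr_i/Z_i$ on $\{|x|\le2K_1Z_j\}$.
- If $i>j$, then $|\nabla^lU_i|\le Cr_iZ_i^nZ_j^{1-n-l}$ on $\{|x|\ge Z_j/(2K_1)\}$, for $l\le2$.

Use Taylor's formula at $0$ in the first case. On the support of the cutoff, the derivatives of order $l\le2$ of the $i$-th term are then at most $CZ_j^{1-l}(2/R)^{|i-j|}r_i$. Summing with (5.5), and using $U_j(0)=w(0)=0$, we obtain
$$
V_j\le C\big(\|\nabla U_j\|_j+r_j+Z_j^\beta[\nabla w]_\beta\big). \tag{5.7}
$$

We also need the qualitative fact that $V_j\in L^1(0,T)$. For $\tau\ge0$ let
$$
\langle F\rangle_\tau^q=\iint\frac{|F(x)-F(x')|^q}{|x-x'|^{2n}(|x-x'|^\beta+\tau)^q}\,dx\,dx' .
$$
For $\tau>0$ this is finite on $\mathcal B$. For $\tau=0$ it is the $\dot B^{n/q+\beta}_{q,q}$ seminorm, which controls $[F]_\beta$. Uniformly in $\tau$, these seminorms obey the Leibniz rule with $L^\infty$. They are also preserved, up to uniform constants, by $\nabla\mathcal S$ and by bi-Lipschitz changes of variables.

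Now $\nabla\theta_j=\omega(x/Z_j)\nabla\theta\in L^\infty_T\mathcal B$. On its support, $\nabla v=\nabla U_j+F$, where
$$F=\nabla w+\omega(x/Z_j)\sum_{i\ne j}\nabla U_i\in L^1_T\big(L^\infty\cap\dot B^{n/q+\beta}_{q,1}\big)$$
by Lemma 6 and the bounds above. Moreover $\langle\nabla U_j\rangle_\tau\le C\|\nabla\theta_j\|_\infty\langle\nabla\theta_j\rangle_\tau$. Apply Gronwall's lemma to
$$
\nabla\theta_j(t)\circ\Phi_t=\nabla\Theta_j-\int_0^t(\nabla v\,\nabla\theta_j)\circ\Phi_{t'}\,dt'. \tag{5.8}
$$
This bounds $\langle\nabla\theta_j\rangle_\tau$ on $[0,T]$ independently of $\tau$. Letting $\tau\to0$ gives $\sigma_j\in L^\infty_TC^\beta$. Hence $V_j\in L^1(0,T)$.

### Step 3. Transport of one layer

Put $\mathcal V(t)=\int_0^t\Pi_jV_j$, and work on the initial interval where $\mathcal V\le1$. Let
$$D_t=\partial_t+(S_jEx+v^j)\cdot\nabla.$$
Note that $Z_j'=-mS_jZ_j$ and $E+mI=\operatorname{diag}(n,\dots,n,0)\ge0$.

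Suppose that $D_tF=G$, or that $F$ is a vector and
$$D_tF+S_j(E+mI)F+(\nabla v^j)F=G. \tag{5.9}$$
We claim that
$$
\|F(t)\|_j\le C\Big(\|F(0)\|_j+\int_0^t\|G\|_j\Big). \tag{5.10}
$$
For two characteristics $x,x'$, the vector $\mathsf d=(x-x')/Z_j$ satisfies $\dot{\mathsf d}=S_j(E+mI)\mathsf d+O(V_j|\mathsf d|)$. By (B3) and $\mathcal V\le1$, this gives $|\mathsf d(t')|\le C|\mathsf d(t)|$ for $t'\le t$. For the same reasons, the forward propagator of (5.9) along a characteristic is bounded. Duhamel's formula, applied first to $F(x)$ and then to $F(x)-F(x')$, proves (5.10).

By symmetry, $v^j_i=c_ix_i$, where
$$c_i(x)=\int_0^1\partial_iv^j_i(x_1,\dots,\tau x_i,\dots,x_n)\,d\tau,\qquad\|c_i\|_j\le CV_j.$$
Consequently the components of $X_j$ satisfy
$$D_t(X_j)_i=c_i(X_j)_i. \tag{5.11}$$
For fixed $F\in C_c^\infty$ we have $\|F(X_j)\|_j\le C\Pi_j$. Applying this to the functions $X_i\partial_iA$ gives $\|D_t[A(X_j)]\|_j\le C\Pi_jV_j$.

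Define $b,\psi$ by
$$D_tb=D_t\psi=0,\qquad b(0)=A(X_j(0)),\qquad\psi(0)=z/Z_j(0).$$
By (B4), $S_jEx+v^j$ equals $v$ along the layer. Therefore $\theta_j=\sqrt{a_j}R^{-j}N_j^{-1}b\cos(N_j\psi)$, and $b$ is supported in $\Omega_j^{2K}$. With $\xi=Z_j\nabla\psi$ and $\zeta=Z_j\nabla b/N_j$,
$$
\nabla\theta_j=\sqrt{a_j}\,e^{m\phi_j}\big(-b\sin(N_j\psi)\,\xi+\cos(N_j\psi)\,\zeta\big). \tag{5.12}
$$
Both $\xi$ and $\zeta$ solve (5.9) with $G=0$. The difference $\xi-\mathbf e_n$ solves it with $G=-(\nabla v^j)\mathbf e_n$ and zero data. Thus (5.10) gives
$$
\begin{gathered}
\|\xi-\mathbf e_n\|_j+\|b-A(X_j)\|_j\le C\mathcal V,\\
N_j^\beta\|\zeta\|_j\le CN_j^{\beta-1}e^{n(1+\beta)\ell_j}\le Ch^{1-\beta}.
\end{gathered}\tag{5.13}
$$
The last inequality uses $(2n+1)\beta\le\gamma$. In addition, $\|b\|_\infty=\|A\|_\infty$ and $\|b\|_j\le C\Pi_j$.

### Step 4. The strain created by one layer

By (5.12),
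$$
\sigma_j=a_je^{2m\phi_j}\Big(\tfrac12b^2\xi\otimes\xi-\tfrac12\Sigma+\mathcal R\Big),\qquad \Sigma=\cos(2N_j\psi)\,b^2\xi\otimes\xi,
$$
where $\mathcal R$ collects the terms containing $\zeta$. The trigonometric factors have $\|\cdot\|_j$ norm at most $CN_j^\beta$. So (5.13) gives
$$\|b^2\xi\otimes\xi\|_j\le C\Pi_j,\qquad\|\mathcal R\|_j\le Ch^{1-\beta}\Pi_j.$$
All terms are supported in the annulus (4.3). By Schauder's estimate, the same two bounds hold after applying $\nabla\mathcal S$.

For the oscillating term we claim that
$$
\|\nabla\mathcal S\Sigma\|_j\le C\Pi_j,\qquad|\nabla\mathcal S\Sigma(0)|\le CN_j^{-\beta}\Pi_j. \tag{5.14}
$$
Rescale space so that $Z_j=1$. Put $F=\sin(2N_j\psi)/(2N_j)$ and $f_l=b^2\xi_l$. Then
$$|F|\le N_j^{-1},\qquad|\nabla F|\le C,\qquad\|f_l\|_j\le C\Pi_j.$$
Since $\mathcal S$ annihilates scalar matrices, we may replace $\Sigma$ by $\Sigma-(\operatorname{tr}\Sigma)I$. The $i$-th row of this matrix is
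$$\sum_lf_l\,Y^{il},\qquad Y^{il}=\partial_iF\,\mathbf e_l-\partial_lF\,\mathbf e_i.$$
Each $Y^{il}$ is bounded and divergence free. If $\varphi_r$ is the kernel of $\dot\Delta_r$, it follows that
$$
\dot\Delta_r\operatorname{div}(f_lY^{il})(x)=\int\nabla\varphi_r(x-x')\cdot Y^{il}(x')\,\big(f_l(x')-f_l(x)\big)\,dx'=O\big(2^{r(1-\beta)}\Pi_j\big).
$$
Together with $\|\Sigma\|_1\le C$, this gives
$$\|\dot\Delta_r\nabla\mathcal S\Sigma\|_\infty\le C\Pi_j\min(2^{-r\beta},2^{rn}),$$
which proves the first bound in (5.14).

Each entry of $\nabla\mathcal S\Sigma(0)$ is a finite sum of integrals $\int G\,\partial_iF$, where $G$ is supported in the annulus and $\|G\|_{C^\beta}\le C\Pi_j$. Mollify $G$ at scale $1/N_j$, and integrate by parts in the mollified term. Both resulting pieces are $O(N_j^{-\beta}\Pi_j)$. This proves (5.14).

Since $e^{2m\phi_j}\Pi_j\le Ce^{\phi_j}$, we conclude that
$$\|\nabla U_j\|_j\le Cr_j. \tag{5.15}$$
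Insert this in (5.7) and use (5.3), (5.5) and (5.6). The result is $\mathcal V\le Ch$. For small $h$, continuity shows that $\mathcal V\le Ch$ on all of $[0,T]$.

By (5.11), each component of $X_j$ changes along the flow by a factor $e^{O(h)}$. Together with (5.12) and (5.13), this **improves (B4)**: both factors $2$ can be replaced by $3/2$.

Finally, $b^2\xi\otimes\xi=A(X_j)^2\,\mathbf e_n\otimes\mathbf e_n+O(h)$ uniformly, with both tensors supported in the annulus. By (4.1), a change of variables and (5.14),
$$\big|s_j-a_jG[A^2/2](\phi_j)\big|\le Ch^\beta r_j.$$
For small $h$, Lemma 7 now gives
$$
|s_j-a_jG_0(\phi_j)|\le\varepsilon r_j. \tag{5.16}
$$

### Step 5. The cascade

By definition,
$$\phi_j=d_j-\sum_{i\ge j}\int_0^ts_i+\int_0^ts_* .$$
Suppose $d_j(t)\le M$. By (B2), $G_0(\phi_i)\le\mathbf 1_{\{d_i>0\}}$ and $r_i\le a_ie^{d_i+1}$. Therefore (5.2) gives
$$
0\le\sum_{i\ge j}\int_0^ta_iG_0(\phi_i)\le\frac h{16}\sum_{i\ge j}(d_i)_+\le\frac{(d_j)_+^2}{32}+\frac{hM}{16},
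$$
$$
\varepsilon\sum_{i\ge j}\int_0^tr_i\le\frac{\varepsilon e}{16(1-\gamma)}\sum_{i\ge j}he^{(1-\gamma)d_i}\le\varepsilon e^M\le\frac1{300}.
$$
With (5.6) and (5.16), we obtain for small $h$
$$
d_j-\frac{(d_j)_+^2}{32}-\frac12\le\phi_j\le d_j+\frac12\qquad\text{whenever }d_j\le M. \tag{5.17}
$$

In particular $\phi_j\ge3$ when $4\le d_j\le28$. The function $d_j$ increases continuously from a value at most $28$. By (B3), it follows that $\phi_j\ge2$, and so $G_0(\phi_j)=1$, whenever $d_j\ge4$. Thus (5.16) gives
$$
-\varepsilon r_j\le s_j\le2a_j\ \text{ for all }j,\qquad s_j\ge a_j-\varepsilon r_j\ge a_j/2\ \text{ if }d_j\ge4. \tag{5.18}
$$

Since $d_0\ge28$, at least $24/h-1$ indices satisfy $4\le d_i\le28$. Their total weight is
$$\sum_{4\le d_i\le28}a_i\ge(24-h)e^{-28\gamma}e^{\gamma L}\ge18e^{\gamma L}.$$
A partial sum $\sum_{i<j}s_i$ either involves only indices with $d_i\ge4$, or involves all such indices. In the first case it is nonnegative. In the second, it is at least $17e^{\gamma L}$ by (5.3) and (5.18).

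Hence $S_j\ge-|s_*|$, which **improves (B3)** by (5.6). Taking the full sum gives $L'\ge17e^{\gamma L}$, which **improves (B1)**. In the other direction,
$$L'\le\sum_{d_i>0}a_i+\varepsilon\sum_ir_i\le\tfrac2\gamma e^{\gamma L}.$$

It remains to bound $\phi_j$ once $d_j>28$. At the time when $d_j=28$ we have $\phi_j\le28.5$. By (B1), the time remaining until $T$ is at most $e^{-\gamma\ell_j}/(16\gamma)$. By (5.18), $S_j\le|s_*|+2e^{\gamma\ell_j}/\gamma$. Thus
$$\phi_j\le29+\frac1{8\gamma^2}\le M-1.$$
Together with (5.17), this **improves (B2)** by the margin $1/2$.

The remaining bounds in (5.1) follow. The upper bounds come from (5.3), (5.4) and (5.15). For the lower bound, choose $j$ with $4\le d_j\le5$. Then $C\|\nabla\theta\|_\infty^2\ge s_j\ge a_j/2\ge he^{\gamma L}/4$.

### Step 6. Closing the bootstrap

At $t=0$, conditions (B2)–(B4) hold by construction. Condition (B1) was used only to control elapsed time, time integrals and the monotonicity of $d_j$. So the argument with $T=0$ proves (B1) at $t=0$.

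The conditions are closed in $T$. To see that they are open, work on a slightly longer compact subinterval of $[0,T^*)$. There:

- $L'$ is continuous;
- all $|S_j|$ are bounded by the single integrable function $|s_*|+\sum_i|s_i|$;
- $|v_i|\le\|\nabla v\|_\infty|x_i|$, by symmetry;
- $|\nabla\theta_j|$ grows along the flow at rate at most $\|\nabla v\|_\infty$.

Hence the margins obtained above keep (B1)–(B4) valid beyond $T$, for a time independent of $j$. This proves the proposition. ∎

## 6. Proofs of Theorem 2 and Corollary 3

*Proof of Theorem 2.* By (B1), $T^*<\infty$. We claim that $L(t)\to\infty$ as $t\to T^*$.

Suppose instead that the increasing function $L$ is bounded. By (5.1) and Lemma 6, $\nabla\theta$ is then bounded and $\nabla v\in L^1(0,T^*;L^\infty)$. So the flow is uniformly bi-Lipschitz. Since $0<n/q<1$, composition with the flow or its inverse is uniformly bounded on $\mathcal B$. Moreover,
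$$
\|\nabla v\|_{\mathcal B}\le\|\nabla w\|_{\mathcal B}+C\|\nabla\theta\|_\infty\|\nabla\theta\|_{\mathcal B},
$$
$$
\|\nabla v\,\nabla\theta\|_{\mathcal B}\le C\big(\|\nabla v\|_\infty\|\nabla\theta\|_{\mathcal B}+\|\nabla\theta\|_\infty\|\nabla v\|_{\mathcal B}\big).
$$
Apply Gronwall's lemma to (5.8), with $\theta$ in place of $\theta_j$. It gives $\nabla\theta\in L^\infty(0,T^*;\mathcal B)$, and hence $\nabla v\in L^1(0,T^*;\mathcal B)$.

Linear transport theory now gives $\theta,\nabla\theta\in C([0,T^*];\mathcal B)$. Lemma 6 gives $\partial_tv,\nabla\pi\in L^1(0,T^*;\mathcal X)$. We therefore have a $q$-solution on the closed interval $[0,T^*]$. Theorem 1 extends it further, a contradiction.

So $L\to\infty$. By (5.1), $17\gamma\le-(e^{-\gamma L})'\le2$. Integrating from $t$ to $T^*$,
$$17\gamma\,(T^*-t)\le e^{-\gamma L(t)}\le2\,(T^*-t).$$
At $t=0$ this gives $\frac12\le T^*\le\frac1{17\gamma}$. With (5.1) it also gives $\|\nabla\theta(t)\|_\infty^2\asymp(T^*-t)^{-1}$, uniformly in $\delta$ and $\eta$.

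Finally, $T_q^*=T^*/\lambda$ with $\lambda=\bar\kappa\delta^2/\bar\mu$, and $|\nabla\rho|\asymp\delta|\nabla\theta|$. The smallness required of $\delta$ and of $\eta=\bar\kappa\delta^2/\bar\mu^2$ is exactly the hypothesis of the theorem. ∎

*Proof of Corollary 3.* By [LTY], divergence-free data in $\mathcal X_q\times\mathcal B_q$ generate a unique local solution with $u\in C_t\mathcal X_q$, $\nabla u\in L^1_t\mathcal B_q$ and $B\in C_t\mathcal B_q$.

Take $n=2$, $p=q$, $u_0=0$ and $B_0=\delta\nabla^\perp\Theta$. Then $B=\delta\nabla^\perp\theta$, where $\theta$ is transported by the flow, and
$$B\otimes B=\delta^2\big(|\nabla\theta|^2I-\nabla\theta\otimes\nabla\theta\big).$$
Absorb the scalar part in the pressure and rescale with $\lambda=\delta^2/\nu$. We obtain (3.2) with $\varrho=1$, $g=0$ and $\eta=\delta^2/\nu^2$. Lemma 6, Proposition 8 and the preceding proof apply unchanged, with [LTY] in place of Theorem 1. ∎
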